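\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\usepackage{bm}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\Nm}{\mathrm{N}}

\newtheorem{tho}{Theorem}[section]
\newtheorem{lemme}[tho]{Lemma}
\newtheorem{defin}[tho]{Definition}
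\newtheorem{prop}[tho]{Proposition}
\newtheorem{conj}[tho]{Conjecture}
\newtheorem{rmk}[tho]{Remark}
\numberwithin{equation}{section}

\title{Soluble fibres and potential density\\ for general conic bundles of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract :} Fix a number field and an integer $d\geqslant 7$. We prove that, for all plane curves $D$ of degree $d$ outside a thin set, every conic bundle $X\to\PP^2$ with discriminant $D$ has, over a suitable number field, $\gg B/\log B$ soluble fibres of height at most $B$. This is within a factor $(\log B)^{1/2}$ of the order of magnitude in the Loughran--Smeets conjecture, with three variables and no upper bound on the degree. In particular rational points on $X$ are potentially dense, as Campana's conjecture predicts, although these threefolds are not known to be unirational once $d\geqslant 9$. The density statement extends to conic bundles over any rational surface. Over $\Q$, we show that for every irreducible polynomial $f$ of even degree, the surface $y_0^2-ay_1^2=f(t)$ has Zariski dense rational points for a set of $a$ of positive lower Dirichlet density. The proof combines the linear sieve with the Galois action on the $2$-torsion of the Jacobian of $D$.

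\tableofcontents

\section*{Notation}
\begin{itemize}
\item[$\bullet$] Number fields are subfields of $\Qb\subset\C$. For a number field $k$, we write $G_k=\Gal(\Qb/k)$ and we let $\cO_k$ be its ring of integers. The letter $p$ denotes a rational prime and $\gp$ a non-zero prime ideal, with residue field $\F_\gp$. The norm of an ideal $\ga$ is $\Nm\ga$.

\item[$\bullet$] Varieties are geometrically integral. If $Y$ is a $k$-scheme, $Y_{k'}$ is its base change to $k'$, and $\overline Y=Y_{\Qb}$.

\item[$\bullet$] The anticanonical height on $\PP^n(k)$ is $H(x)=\prod_v\max_i|x_i|_v^{n+1}$, where $|\cdot|_v$ is the normalised absolute value of $k_v$. It is invariant under the automorphisms of $k$. The number of points of height at most $B$ has order of magnitude $B$.

\item[$\bullet$] A set of rational points of a variety $Y$ is \emph{thin} if it lies in the union of a proper closed subset and of finitely many sets $\psi(Y'(k))$, with $\psi:Y'\to Y$ a generically finite dominant morphism of degree at least $2$. We say that $Y$ has the \emph{Hilbert property} over $k$ if $Y(k)$ is not thin. This implies that $Y(k)$ is Zariski dense. By a theorem of Cohen and Serre \cite[§13.1]{SerreMW}, there is $\delta=\delta(n)>0$ such that every thin subset $E$ of $\PP^n(k)$ satisfies
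\begin{equation}\label{thin}\tag{0.1}
\#\{x\in E: H(x)\leqslant B\}\ll_E B^{1-\delta}.
\end{equation}

\item[$\bullet$] We write $\Br Y=H^2_{\text{\'et}}(Y,\mathbb G_m)$ and refer to \cite{CTS} for its standard properties. The value of $\beta\in\Br Y$ at a point $x$ is $\beta(x)$. Groups killed by $2$ are regarded as $\F_2$-vector spaces.

\item[$\bullet$] For a smooth projective curve $D$ of genus $g$, we put $V(D)=H^1_{\text{\'et}}(\overline D,\F_2)$. This space has dimension $2g$, and the cup product is a non-degenerate alternating form on it. As a Galois module it is the $2$-torsion of the Jacobian of $D$.

\item[$\bullet$] Implied constants may depend on everything except $B$ and the parameters defined in terms of $B$. Lower bounds are meant for all sufficiently large $B$.
\end{itemize}

\section{Introduction}\label{sec1}

\paragraph{Motivation and first definitions.} A \emph{conic bundle} is a dominant morphism $\pi:X\to S$ of smooth projective varieties whose generic fibre is a smooth conic. This conic defines an element of $\Br k(S)[2]$, which we call the \emph{class} of $\pi$. When $S$ is a surface, the \emph{discriminant} of $\pi$ is the union of the curves of $\overline S$ along which the image of this class in $\Br\Qb(S)$ is ramified. For a standard conic bundle, it is the curve over which the fibres are singular. When $S=\PP^n$, our object of study is
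\[
N_k(\pi,B):=\#\{x\in\PP^n(k): H(x)\leqslant B,\ x\in\pi(X(k))\}.
\]

\paragraph{The Loughran--Smeets conjecture.} Let $\Delta(\pi)$ be half the number of prime divisors of $\PP^n_k$ along which the class of $\pi$ is ramified. Serre \cite{Serre90} over $\Q$, and Loughran and Smeets \cite[th.~1.2]{LS} over number fields, proved that
\begin{equation}\label{upper}
N_k(\pi,B)\ll \frac{B}{(\log B)^{\Delta(\pi)}}.
\end{equation}
Serre asked whether this is sharp. For conic bundles the expected answer reads as follows, and a value for the constant is proposed in \cite{LRS}.

\begin{conj}[{\cite[conj.~1.6]{LS}}]\label{conjLS}
If some smooth fibre of $\pi$ has a $k$-point, then $N_k(\pi,B)\sim cB(\log B)^{-\Delta(\pi)}$ for some $c>0$.
\end{conj}

The table lists some of the main cases treated over $\Q$.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Base & Family & Result & Author(s)\\
\hline
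$\PP^2$ & diagonal conics & asymptotic & Guo \cite{Guo}, Loughran--Rome--Sofos \cite{LRS}\\
\hline
$\PP^5$ & all plane conics & asymptotic & Gamburd--Ghosh--Sarnak--Whang \cite{GGSW}\\
\hline
$\PP^1$ & at most three singular fibres & order & Sofos \cite{Sofos16}\\
\hline
$\PP^1$ & rational singular fibres & order & Loughran--Matthiesen \cite{LM}\\
\hline
$\PP^n$ & coefficients of degree $d$, & asymptotic & Destagnol--Lyczak--Sofos \cite{DLS},\\
 & with $n$ exponentially large in $d$ & & Da Silva \cite{DaSilva}, Sofos \cite{Sofos26}\\
\hline
\end{tabular}
\end{center}

In all these cases the ramification locus has small degree, or is a union of hyperplanes, or has a degree which is tiny compared with $n$. Our starting point is the work of Da Silva \cite{DaSilva}, where the last condition is imposed by the circle method. We ask what can be said when $n$ is fixed and the ramification locus is irreducible of large degree.

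\paragraph{Potential density.} In that range the difficulty is not the power of $\log B$. It is not even known that the soluble fibres are Zariski dense, and over $\PP^2$ this remains open if one is allowed to enlarge the ground field. Recall that rational points on $X$ are \emph{potentially dense} if $X(k)$ is Zariski dense for some number field $k$. A conic bundle over a rational surface is rationally connected, so Campana's conjecture \cite{Campana} predicts potential density. One also expects the Hilbert property over some number field; see \cite{CZ}.

Potential density holds for geometrically unirational varieties. Conic bundles over $\PP^2$ with discriminant of degree at most $8$ are geometrically unirational by Mella \cite{Mella} (see also \cite{KM}), and there are special unirational examples of arbitrarily large degree \cite{MM}. General conic bundles of large degree, on the other hand, are a classical candidate for rationally connected varieties which are not unirational. Diller, Ji and Riedl \cite{DJR} have recently shown that they have no rational multisection of degree two when the discriminant is very general of degree at least $18$.

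\paragraph{Main results.} We produce rational points on general conic bundles of any degree without constructing rational multisections. The meaning of ``general'' is arithmetic.

\begin{defin}\label{large}
A smooth projective curve $D$ over a number field $k_0$ has \emph{large Galois image} if the image of $G_{k_0}$ in $\mathrm{GL}(V(D))$ contains the orthogonal group $\mathrm O(q)$ of some quadratic form $q$ whose polar form is the cup product.
\end{defin}

\begin{tho}\label{THA}
Let $k_0$ be a number field and let $d\geqslant7$.
\begin{enumerate}
\item[$(i)$] Outside a thin subset of $\PP^{d(d+3)/2}(k_0)$, the plane curves of degree $d$ over $k_0$ are smooth and have large Galois image.
\item[$(ii)$] Let $D$ be a smooth plane curve of degree $d$ over $k_0$ with large Galois image. Let $\pi:X\to\PP^2$ be any conic bundle over a number field whose discriminant is $\overline D$. Then there is a number field $k_1$ such that, for every finite Galois extension $k/k_0$ containing $k_1$, we have
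\[
N_k(\pi,B)\gg\frac{B}{\log B},
\]
and $X$ has the Hilbert property over $k$. In particular, rational points on $X$ are potentially dense.
\end{enumerate}
\end{tho}

By \eqref{thin}, the theorem applies to $100\%$ of the plane curves of degree $d$ over $k_0$, ordered by height. Each of them is the discriminant of $2^{(d-1)(d-2)}-1$ conic bundles over $\Qb$, up to birational equivalence over $\PP^2$, and all of these are covered. Since $\Delta(\pi)\geqslant1/2$, the bound \eqref{upper} gives $N_k(\pi,B)\ll B/(\log B)^{1/2}$. The power of $B$ in Theorem \ref{THA} is therefore the right one.

The plane may be replaced by any rational surface.

\begin{tho}\label{THB}
Let $S$ be a smooth projective surface which is birational to $\PP^2$ over $k_0$, and let $L$ be a very ample divisor on $S$. For every sufficiently large $e$, the following holds for all $D\in|eL|(k_0)$ outside a thin set. The curve $D$ is smooth, and every conic bundle over $\overline S$ with discriminant $\overline D$ has the Hilbert property over some number field.
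\end{tho}

With no assumption on the Galois image, we still reach a subgroup of dimension about $d^2-5d$ in a group of dimension about $d^2-3d$. The residue of a conic bundle is the element of $V(D)$ defined in section \ref{sec2}.

\begin{tho}\label{THC}
Let $D$ be any smooth plane curve of degree $d$ over $\Qb$. There is a subspace $W\subseteq V(D)$ of codimension at most $2d-1$ such that every conic bundle over $\PP^2$ with discriminant $D$ and residue in $W$ has the Hilbert property over some number field.
\end{tho}

The same method gives a result over $\Q$, with no field extension, for surfaces with arbitrarily many singular fibres.

\begin{tho}\label{THD}
Let $f\in\Z[t]$ be irreducible over $\Q$ of even degree $d\geqslant2$. For square-free $a\geqslant1$, let $\pi_a:X_a\to\PP^1$ be a conic bundle over $\Q$ with generic fibre $y_0^2-ay_1^2=f(t)y_2^2$. Let $\mathcal G$ be the set of those $a$ for which
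\[
\limsup_{B\to+\infty}\frac{\log B}{B}\,N_\Q(\pi_a,B)>0.
\]
Then $\liminf_{s\to1^+}(s-1)\sum_{a\in\mathcal G}a^{-s}>0$, and $X_a$ has the Hilbert property over $\Q$ for every $a\in\mathcal G$.
\end{tho}

For conic bundle surfaces with a rational point, density is known when there are at most seven singular fibres \cite{KM}. It is also known for some families in which the singular fibres lie over points of very small degree \cite{BMS,AW}. For random conic bundle surfaces, Frei and Sofos \cite{FS} prove the Hasse principle, which concerns the existence of a rational point rather than density.

\begin{rmk}
We do not prove Conjecture \ref{conjLS}: a factor $(\log B)^{1/2}$ separates our lower bound from \eqref{upper}. Nor do we prove potential density for all conic bundles. Theorem \ref{THA} needs the class of $\pi$ to have many Galois conjugates, so that $X$ is only defined over a much larger field than $D$. It does not apply to a conic bundle defined over $k_0$ itself, nor to the diagonal families of \cite{DaSilva}, whose ramification locus is reducible. Theorems \ref{THC} and \ref{THD} do not identify the subspace $W$ or the set $\mathcal G$.
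\end{rmk}

\noindent\textbf{Outline of the proof :} The obstacle in all these problems is that nothing can be proved about the large prime factors of $F(x)$, where $F=0$ is the equation of $D$. We only use that there are few of them. In section \ref{sec2} we place all the conic bundles with discriminant $D$ over a single number field. In section \ref{sec III} the linear sieve provides $\gg B/\log B$ points $x$ for which $F(x)$ has at most $2d$ prime factors outside a fixed set. Each such prime imposes one linear condition on the classes which vanish at $x$. These classes lie in a space of dimension $(d-1)(d-2)$, so many of them do vanish at $x$ (Theorem \ref{kernel}). We do not know which ones, but Galois conjugate classes have the same counting function, so it is enough that \emph{some} conjugate of the given class vanishes (Theorem \ref{criterion}). In section \ref{sec5} we check that the Galois orbits are large enough for this. Section \ref{sec6} concludes.

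Using almost primes to prove that at least one member of a finite family behaves as expected is an idea that goes back to Gupta and Murty \cite{GM} and Heath-Brown \cite{HB}, in their work on Artin's conjecture. Choosing a class in a large group after the bad primes are known is in the spirit of Shafarevich's shrinking procedure, which Demeio \cite{Demeio} has recently brought into the fibration method. We do not know of an earlier use of Galois conjugation to pass from some class to a prescribed one.

\section{The conic bundles with a given discriminant}\label{sec2}

Let $S$ be a smooth projective geometrically rational surface over $k_0$, and let $D\subset S$ be a smooth geometrically connected curve. The following is a special case of the Artin--Mumford exact sequence \cite[th.~1]{AM}. The equivariance comes from the functoriality of residues.

\begin{prop}\label{AMseq}
The residue along $\overline D$ is a $G_{k_0}$-equivariant isomorphism
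\[
\Br(\overline S\smallsetminus\overline D)[2]\longrightarrow V(D).
\]
\end{prop}

By purity, the class over $\Qb$ of a conic bundle with discriminant $\overline D$ belongs to $\Br(\overline S\smallsetminus\overline D)[2]$. Its image in $V(D)$ is non-zero, and we call it the \emph{residue} of the conic bundle. Conversely, every non-zero element of $V(D)$ is the residue of a conic bundle, which is unique up to birational equivalence over $\overline S$ \cite{AM,Sarkisov}. We shall not need this converse.

\paragraph{Descent to a number field.} We have to descend a whole group of classes, together with its Galois action.

\begin{lemme}\label{descent}
Let $U$ be a dense open subset of $\PP^n_{k_0}$, let $x_0\in U(k_0)$, and let $V\subseteq\Br(\overline U)[2]$ be a finite $G_{k_0}$-stable subgroup. There are a finite Galois extension $k_1/k_0$ and a homomorphism $V\to\Br(U_{k_1})[2]$ with the following properties. Let $k/k_0$ be a finite Galois extension containing $k_1$, and write $\beta_k$ for the image of $\beta\in V$ in $\Br U_k$. Then
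\begin{enumerate}
\item[$(i)$] the image of $\beta_k$ in $\Br\overline U$ is $\beta$;
\item[$(ii)$] $\beta_k(x_0)=0$;
\item[$(iii)$] $\sigma(\beta_k)=(\sigma\beta)_k$ for all $\sigma\in G_{k_0}$.
\end{enumerate}
\end{lemme}
\begin{proof}
The group $\Br\overline U$ is the direct limit of the groups $\Br U_k$. A basis of $V$ therefore lifts to $2$-torsion classes over some finite Galois extension $k'/k_0$. Extending by linearity gives a homomorphism $\beta\mapsto\beta_{k'}$ which satisfies $(i)$. The classes
\[
\beta_{k'}(x_0)\in\Br k',\qquad \sigma(\beta_{k'})-(\sigma\beta)_{k'}\in\Br U_{k'}\qquad(\beta\in V,\ \sigma\in G_{k_0})
\]
are finite in number, and they all vanish over $\Qb$. They thus vanish over a finite Galois extension $k_1/k_0$ containing $k'$, and over every larger field.
\end{proof}

\paragraph{From Brauer classes to rational points.} For a $k$-variety $U$ and $\beta\in\Br U$, we set
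\[
Z(\beta):=\{x\in U(k):\beta(x)=0\}.
\]
If $U$ is open in $\PP^n_k$, we let $Z(\beta,B)$ be the number of points of $Z(\beta)$ of height at most $B$.

\begin{lemme}\label{transfer}
Let $\pi:X\to S$ be a conic bundle over $k$, where $S$ has any dimension. Let $U\subseteq S$ be a dense open subset, and let $\beta\in\Br U$ restrict to the class of $\pi$ at the generic point.
\begin{enumerate}
\item[$(i)$] If $S=\PP^n$, then $N_k(\pi,B)=Z(\beta,B)+O(B^{1-\delta})$.
\item[$(ii)$] If $Z(\beta)$ is not thin, then $X$ has the Hilbert property over $k$.
\end{enumerate}
\end{lemme}
\begin{proof}
Over some dense open subset $U'\subseteq U$, the morphism $\pi$ is a smooth family of conics. It defines a class in $\Br U'$, which equals $\beta|_{U'}$ because $\Br U'\to\Br k(S)$ is injective. For $x\in U'(k)$, the fibre $\pi^{-1}(x)$ thus has a $k$-point if and only if $\beta(x)=0$, and it is then isomorphic to $\PP^1_k$. Part $(i)$ follows from \eqref{thin} applied to the complement of $U'$.

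A theorem of Bary-Soroker, Fehm and Petersen \cite[th.~1.1]{BFP} states that the source of a dominant morphism of $k$-varieties has the Hilbert property as soon as the fibres above a non-thin set of rational points are varieties with the Hilbert property. Since $\PP^1_k$ has this property, part $(ii)$ follows.
\end{proof}

\section{Application of the linear sieve}\label{sec III}

In this section $k$ is a number field of degree $\nu$, and $n\geqslant1$. Let $F\in\cO_k[X_0,\ldots,X_n]$ be a form of degree $d\geqslant1$ which is irreducible over $k$. Let $D\subset\PP^n_k$ be its zero locus and $U$ the complement of $D$. We say that $x\in\PP^n(k)$ \emph{meets $D$ at $\gp$} if the reduction of $x$ in $\PP^n(\F_\gp)$ is a zero of $F$.

Let $\Sigma_0$ consist of the archimedean places and of the primes $\gp$ such that $F$ vanishes at every point of $\F_\gp^{n+1}$. This set is finite, since such primes divide any non-zero value of $F$ on $\cO_k^{n+1}$.

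\begin{prop}\label{almostprime}
Let $\Sigma\supseteq\Sigma_0$ be a finite set of places. For each $v\in\Sigma$, let $\Omega_v\subseteq U(k_v)$ be a non-empty open set. There are $\gg B/\log B$ points $x\in U(k)$ of height at most $B$ which lie in $\Omega_v$ for all $v\in\Sigma$ and which meet $D$ at no more than $2d$ primes outside $\Sigma$.
\end{prop}

This is a standard type of statement. We give the proof because it is essential that the bound $2d$ does not depend on $k$ or on $\Sigma$. We use the lower bound of the linear sieve in the following form.

\begin{lemme}[{\cite[th.~1]{Iwaniec}}]\label{linear}
Let $h$ be a multiplicative function on the square-free integers, with $0\leqslant h(p)<1$. Assume that, for some constant $C_0$,
\begin{equation}\label{dim1}
\prod_{w\leqslant p<w'}(1-h(p))^{-1}\leqslant\frac{\log w'}{\log w}\left(1+\frac{C_0}{\log w}\right)\qquad(2\leqslant w<w').
\end{equation}
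Let $(a_i)$ be a finite family of positive integers and let $\cX>0$. Put $r_m=\#\{i:m\mid a_i\}-h(m)\cX$. Fix $s\in(2,4]$, and let $Y=z^s$ and $\Pi(z)=\prod_{p<z}p$. Then
\[
\#\{i:\gcd(a_i,\Pi(z))=1\}\geqslant\cX\prod_{p<z}(1-h(p))\left(\frac{2e^\gamma\log(s-1)}{s}+o(1)\right)-\sum_{\substack{m<Y\\ m\mid\Pi(z)}}|r_m|,
\]
where the term $o(1)$ tends to $0$ as $z\to+\infty$, at a rate depending only on $C_0$ and $s$.
\end{lemme}

We also count lattice points. Write $k_\R=k\otimes_\Q\R$.

\begin{lemme}\label{lattice}
Let $\cK\subset k_\R^{n+1}$ be a compact parallelepiped with non-empty interior, and let $C>0$. There is $c>0$ such that, for $P\geqslant1$, $Q=P^\nu$, every $\bm y\in\cO_k^{n+1}$ and every non-zero ideal $\ga$ with $\Nm\ga\leqslant CQ$, we have
\[
\#\{\bm x\in\cO_k^{n+1}\cap P\cK:\bm x\equiv\bm y\bmod\ga\}=c\left(\frac{Q}{\Nm\ga}\right)^{n+1}\left(1+O\left(\left(\frac{\Nm\ga}{Q}\right)^{1/\nu}\right)\right),
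\]
uniformly in $P$, $\bm y$ and $\ga$.
\end{lemme}
\begin{proof}
Put $R=(\Nm\ga)^{1/\nu}$, so that $R\ll P$. By Minkowski's theorem, $\ga$ contains some $\xi\neq0$ whose conjugates are all $O(R)$. Since $\xi\cO_k\subseteq\ga$, every point of $k_\R$ is at distance $O(R)$ from $\ga$. The Voronoi cell of the lattice of vectors with coordinates in $\ga$ therefore has diameter $O(R)$, and its volume is a constant times $(\Nm\ga)^{n+1}$. The main term is the volume of $P\cK$ divided by the volume of a cell. The error is at most the number of cells which meet the boundary of $P\cK$, and these cells lie in a set of volume $O(Q^{n+1}R/P)$.
\end{proof}

The rest of this section proves Proposition \ref{almostprime}.

\paragraph{Step 1 : the sequence to be sifted.} By weak approximation there is a point of $U(k)$ lying in every $\Omega_v$. Let $\bm x_0\in\cO_k^{n+1}$ represent it. Choose an ideal $\gm$, supported on the finite places of $\Sigma$, so divisible that the following holds. For every finite $\gp\in\Sigma$, each vector $\bm x\equiv\bm x_0\bmod\gm$ represents a point of $\Omega_\gp$, and the least $\gp$-adic valuation of its coordinates is the same as for $\bm x_0$.

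Choose also a compact parallelepiped $\cK\subset k_\R^{n+1}$ with $\bm x_0$ in its interior. We take it so small that, for every archimedean $v$, the $v$-component of each element of $\cK$ is non-zero and represents a point of $\Omega_v$. For $P$ large we put $Q=P^\nu$ and
\[
\cA:=\{\bm x\in\cO_k^{n+1}\cap P\cK:\bm x\equiv\bm x_0\bmod\gm\}.
\]
Every $\bm x\in\cA$ represents a point which lies in all the $\Omega_v$ and has height at most $C_1Q^{n+1}$, for some constant $C_1$. We choose $P$ so that $C_1Q^{n+1}=B$. Finally we set
\[
\varepsilon=\frac1{8d},\qquad Y=Q^{1-\varepsilon},\qquad z=Q^{1/2-\varepsilon}.
\]
Then $s=\log Y/\log z$ is a fixed number in $(2,4]$.

\paragraph{Step 2 : labelling prime ideals by rational primes.} List the primes outside $\Sigma$ as $\gp_1,\gp_2,\ldots$, by non-decreasing norm, and let $p_j$ be the $j$-th rational prime. The prime ideal theorem gives $\Nm\gp_j\sim j\log j\sim p_j$. For square-free $m$, put $\gd_m=\prod_{p_j\mid m}\gp_j$. Since $\Nm\gp_j\leqslant p_j^{1+\varepsilon}$ for all but finitely many $j$, we have
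\begin{equation}\label{label}
\Nm\gd_m\ll m^{1+\varepsilon}.
\end{equation}

Let $h(m)$ be the proportion of the vectors modulo $\gd_m$ at which $F$ vanishes. The function $h$ is multiplicative, and $h(p)<1$ because $\Sigma\supseteq\Sigma_0$. Let $K/k$ be the field of definition of one absolutely irreducible factor of $F$. Let $\rho(\gp)$ be the number of primes of $K$ above $\gp$ of relative degree one. For all but finitely many $\gp$, this is the number of absolutely irreducible factors of $F\bmod\gp$ which are defined over $\F_\gp$. The Lang--Weil estimate therefore gives
\[
h(p_j)=\frac{\rho(\gp_j)}{\Nm\gp_j}+O\left((\Nm\gp_j)^{-3/2}\right).
\]
We apply the prime ideal theorem in $K$, and use that $\log\Nm\gp_j=\log p_j+O(1)$. This yields $\sum_{p<w}h(p)=\log\log w+c_1+O(1/\log w)$ for some constant $c_1$. As $h(p)\ll1/p$, it follows that, for some $c_2>0$,
\begin{equation}\label{mertens}
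\prod_{p<w}(1-h(p))=\frac{c_2}{\log w}\left(1+O\left(\frac1{\log w}\right)\right)\qquad(w\geqslant2).
\end{equation}
In particular \eqref{dim1} holds.

\paragraph{Step 3 : sifting.} For $\bm x\in\cA$, let $a_{\bm x}$ be the product of the primes $p_j<z$ such that $\gp_j\mid F(\bm x)$. If $m\mid\Pi(z)$, then $m$ divides $a_{\bm x}$ if and only if $\gd_m$ divides $F(\bm x)$. Together with the congruence modulo $\gm$, this condition defines $h(m)(\Nm\gd_m)^{n+1}$ residue classes modulo $\gm\gd_m$.

For $m<Y$, the bound \eqref{label} gives $\Nm\gd_m\ll Q^{1-\varepsilon^2}$. Put $\cX=c(Q/\Nm\gm)^{n+1}$. Lemma \ref{lattice} then shows that $r_m\ll h(m)\cX Q^{-\varepsilon^2/\nu}$. Hence
\[
\sum_{\substack{m<Y\\ m\mid\Pi(z)}}|r_m|\ll\cX Q^{-\varepsilon^2/\nu}\prod_{p<z}(1+h(p))\ll\cX Q^{-\varepsilon^2/\nu}\log Q.
\]
By Lemma \ref{linear} and \eqref{mertens}, the set $\cA'=\{\bm x\in\cA:a_{\bm x}=1\}$ satisfies $\#\cA'\gg Q^{n+1}/\log Q$.

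Let $\bm x\in\cA'$. Then $F(\bm x)$ is a non-zero element of $\cO_k$ of norm $O(Q^d)$. When $Q$ is large, its prime factors outside $\Sigma$ all have norm at least $z/2$. Since $(2d+1)(1/2-\varepsilon)\geqslant d+1/8$, there are at most $2d$ of them.

\paragraph{Step 4 : returning to projective space.} Suppose that a prime $\gp\notin\Sigma$ divides all the coordinates of some $\bm x\in\cA'$. It then divides $F(\bm x)$ and a non-zero coordinate of $\bm x$, so that $z/2\leqslant\Nm\gp\ll Q$. By Lemma \ref{lattice}, the number of such $\bm x$ is
\[
\ll\sum_{\Nm\gp\geqslant z/2}\left(\frac Q{\Nm\gp}\right)^{n+1}\ll\frac{Q^{n+1}}z.
\]
We discard these vectors, and $\gg Q^{n+1}/\log Q$ remain. The point represented by a remaining vector $\bm x$ meets $D$ at $\gp\notin\Sigma$ if and only if $\gp\mid F(\bm x)$.

By the choice of $\gm$, the ideal generated by the coordinates is the same for all remaining vectors. If two of them are proportional, their ratio is therefore a unit. By the choice of $\cK$, the conjugates of this unit are bounded independently of $P$, so it belongs to a fixed finite set. Each point of $\PP^n(k)$ is thus represented $O(1)$ times. Since $Q^{n+1}/\log Q\gg B/\log B$, Proposition \ref{almostprime} is proved.\qed

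\section{Proportion of points at which many Brauer classes vanish}\label{sec4}

We keep the notation $k,F,d,D,U$ of section \ref{sec III}. For a subgroup $A\subseteq\Br(U)[2]$ and $x\in U(k)$, we consider the subspace
\[
A_x:=\{\beta\in A:\beta(x)=0\}.
\]
The next result bounds its codimension independently of $A$.

\begin{tho}\label{kernel}
Let $A$ be a finite subgroup of $\Br(U)[2]$. Let $T$ be a finite set of places such that, for every $v\notin T$, there is a point of $U(k_v)$ at which all the elements of $A$ vanish. Then
\[
\#\{x\in U(k):H(x)\leqslant B,\ \codim_AA_x\leqslant2d+\#T-1\}\gg\frac B{\log B}.
\]
\end{tho}
\begin{proof}
Choose a finite set of places $\Sigma\supseteq\Sigma_0\cup T$ so large that every element of $A$ extends to $\Br\mathcal U$, where $\mathcal U$ is the complement of $F=0$ in projective space over the ring of $\Sigma$-integers. Suppose that $\gp\notin\Sigma$ and that $x\in U(k)$ does not meet $D$ at $\gp$. Then $x$ extends to a point of $\mathcal U$ with values in the ring of integers of $k_\gp$. The Brauer group of this ring is trivial, so $\inv_\gp\beta(x)=0$ for all $\beta\in A$.

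For $v\in\Sigma\smallsetminus T$, let $\Omega_v$ be the set of points of $U(k_v)$ at which all the elements of $A$ vanish. It is non-empty by assumption, and it is open because evaluation of a Brauer class is locally constant. For $v\in T$, put $\Omega_v=U(k_v)$.

Let $x$ be one of the $\gg B/\log B$ points given by Proposition \ref{almostprime}. Let $T_x$ be the union of $T$ and of the set of primes outside $\Sigma$ at which $x$ meets $D$. Then $\#T_x\leqslant2d+\#T$, and $\inv_v\beta(x)=0$ for all $\beta\in A$ and all $v\notin T_x$.

By the Albert--Brauer--Hasse--Noether theorem, an element of $\Br k$ vanishes if and only if its local invariants do, and these invariants always add up to zero. Hence $A_x$ is the kernel of the linear map
\[
A\longrightarrow\left(\tfrac12\Z/\Z\right)^{T_x},\qquad\beta\longmapsto(\inv_v\beta(x))_{v\in T_x},
\]
and the image of this map consists of vectors whose coordinates add up to zero. This image has dimension at most $2d+\#T-1$.
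\end{proof}

The subspace $A_x$ depends on $x$ in a way that we cannot control. Galois conjugation removes the need to control it.

\begin{tho}\label{criterion}
Let $D\subset\PP^n_{k_0}$ be a geometrically integral hypersurface of degree $d$, with complement $U$. Let $V\subseteq\Br(\overline U)[2]$ be a finite $G_{k_0}$-stable subgroup, and let $\alpha\in V$. Assume that the orbit $G_{k_0}\alpha$ meets every subspace of $V$ of codimension at most $2d-1$. Let $k_1$ and $\beta\mapsto\beta_k$ be given by Lemma \ref{descent}, for some $x_0\in U(k_0)$. Then, for every finite Galois extension $k/k_0$ containing $k_1$, we have
\[
Z(\alpha_k,B)\gg\frac B{\log B}.
\]
In particular, $Z(\alpha_k)$ is not thin.
\end{tho}
\begin{proof}
The form defining $D$ remains irreducible over $k$. By Lemma \ref{descent}$(i)$, the map $\beta\mapsto\beta_k$ identifies $V$ with a subgroup $A$ of $\Br(U_k)[2]$. By Lemma \ref{descent}$(ii)$, all the elements of $A$ vanish at $x_0$. Theorem \ref{kernel} thus applies with $T=\emptyset$, and gives $\gg B/\log B$ points $x\in U(k)$ of height at most $B$ such that $\codim_AA_x\leqslant2d-1$. By assumption, each of these points belongs to $Z(\beta_k)$ for at least one $\beta\in G_{k_0}\alpha$. Therefore
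\begin{equation}\label{orbitsum}
\sum_{\beta\in G_{k_0}\alpha}Z(\beta_k,B)\gg\frac B{\log B}.
\end{equation}

Let $\sigma\in G_{k_0}$. Since $k/k_0$ is Galois and $U$ is defined over $k_0$, the element $\sigma$ acts on $U(k)$, on $\Br U_k$ and on $\Br k$. By Lemma \ref{descent}$(iii)$, for every $x\in U(k)$ we have
\[
(\sigma\alpha)_k(\sigma x)=\sigma\big(\alpha_k(x)\big)\qquad\text{and}\qquad H(\sigma x)=H(x).
\]
So $x\mapsto\sigma x$ is a height-preserving bijection from $Z(\alpha_k)$ onto $Z((\sigma\alpha)_k)$. All the terms of \eqref{orbitsum} are therefore equal to $Z(\alpha_k,B)$, and there are at most $\#V$ of them. The last assertion follows from \eqref{thin}.
\end{proof}

\section{Computing the Galois orbits}\label{sec5}

We first check that a large Galois image implies the hypothesis of Theorem \ref{criterion}.

\begin{lemme}\label{orbits}
Let $D$ be a curve of genus $g\geqslant2$ over $k_0$ with large Galois image. The $G_{k_0}$-orbit of any non-zero $\alpha\in V(D)$ meets every subspace of $V(D)$ of codimension less than $g$.
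\end{lemme}
\begin{proof}
Let $q$ be as in Definition \ref{large}. By Witt's extension theorem, the orbit of $\alpha$ under $\mathrm O(q)$ is the set of non-zero $\beta$ with $q(\beta)=q(\alpha)$. Let $W$ be a subspace of dimension at least $g+1$. The cup product is non-degenerate on a space of dimension $2g$, so it does not vanish identically on $W$. Neither does $q$, which thus takes the value $1$ on $W$. Since $\dim W\geqslant3$, the Chevalley--Warning theorem shows that $q$ also takes the value $0$ at some non-zero vector of $W$.
\end{proof}

It remains to show that most curves have large Galois image. We rely on the following theorem of Janssen \cite{Janssen}; see \cite[th.~3]{Beauville} for this formulation.

\begin{tho}[Janssen]\label{janssen}
Let $\Lambda$ be a free $\Z$-module of finite rank with a unimodular alternating form. Let $\mathcal V$ be a generating subset of $\Lambda$, and let $\Gamma$ be the group generated by the transvections $\lambda\mapsto\lambda+\langle\lambda,\xi\rangle\xi$ for $\xi\in\mathcal V$. Assume that $\mathcal V$ is a single $\Gamma$-orbit, and that it contains six elements whose intersection diagram is the Dynkin diagram $E_6$. Then the image of $\Gamma$ in $\mathrm{GL}(\Lambda/2\Lambda)$ is either the symplectic group, or the group $\mathrm O(q)$ of a quadratic form $q$ whose polar form is $\langle\cdot,\cdot\rangle\bmod2$.
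\end{tho}

In both cases the image contains such a group $\mathrm O(q)$. The next proposition is deduced by a standard argument. For plane curves, its topological part is contained in \cite[th.~4]{Beauville}.

\begin{prop}\label{generic}
Let $S$ be a smooth projective geometrically rational surface over $k_0$. Let $L$ be a very ample divisor on $S$, and let $e\geqslant4$. Outside a thin subset of $|eL|(k_0)$, the members of $|eL|$ are smooth curves with large Galois image.
\end{prop}
\begin{proof}
Let $\mathcal H\subset|eL|$ be the dense open subset of smooth members. These are geometrically connected, since they are ample.

We first work over $\C$. Let $D\in\mathcal H(\C)$, let $\Lambda=H_1(D(\C),\Z)$, and let $\mathcal V\subset\Lambda$ be the set of vanishing cycles of the linear system. The surface $S(\C)$ is simply connected. By Lefschetz theory \cite{Lamotke}, the set $\mathcal V$ generates $\Lambda$, the monodromy group is the group $\Gamma$ generated by the associated transvections, and any two vanishing cycles are conjugate under $\Gamma$ up to sign.

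We now find an $E_6$ diagram. Fix $y\in S(\C)$, and sections $s_0,s_1,s_2$ of $L$ such that $s_0(y)\neq0$ and such that $u=s_1/s_0$ and $w=s_2/s_0$ are local coordinates centred at $y$. Consider the linear subsystem of $|eL|$ spanned by $s_0^{e-3}s_1^3$ and by the sections vanishing to order at least $4$ at $y$. Since $e\geqslant4$, its only base point is $y$. By Bertini's theorem, its general member is smooth away from $y$. At $y$ this member has an equation
\[
u^3+c\,w^4+(\text{terms of weight}>1)=0\qquad(c\neq0),
\]
where $u$ and $w$ have weights $1/3$ and $1/4$. This is a singularity of type $E_6$. It can be morsified inside $|eL|$, by adding a small general affine function of $u$ and $w$ to the equation. The vanishing cycles of the singularity thus give elements of $\mathcal V$, and six of them have intersection diagram $E_6$.

In particular there are $\xi,\xi'\in\mathcal V$ with $\langle\xi,\xi'\rangle=1$. The corresponding transvections generate a group which acts on $\Z\xi\oplus\Z\xi'$ as $\mathrm{SL}_2(\Z)$, so $-\xi\in\Gamma\xi$. Hence $\mathcal V$ is a single orbit. By Theorem \ref{janssen} and Poincar\'e duality, the monodromy group on $H^1(D(\C),\F_2)$ contains a group $\mathrm O(q)$.

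We return to $k_0$. The spaces $V(D)$ form an \'etale local system on $\mathcal H$, with a finite monodromy group $G$. This group contains the geometric monodromy group, and hence a group $\mathrm O(q)$. Apply Hilbert's irreducibility theorem \cite[prop.~3.3.1]{SerreTG} to the corresponding connected $G$-cover of $\mathcal H$. It shows that, for all $D\in\mathcal H(k_0)$ outside a thin set, the image of $G_{k_0}$ in $\mathrm{GL}(V(D))$ is the whole of $G$, under an identification of the fibres which respects cup products.
\end{proof}

\section{Proof of Theorems \ref{THA}--\ref{THD}}\label{sec6}

\paragraph{Proof of Theorem \ref{THA}.} Part $(i)$ is Proposition \ref{generic}, with $S=\PP^2$, with $L$ a line and with $e=d$.

For part $(ii)$, put $U=\PP^2_{k_0}\smallsetminus D$ and $V=\Br(\overline U)[2]$. We identify $V$ with $V(D)$ by Proposition \ref{AMseq}. Let $\alpha\in V$ be the class of $\pi$ over $\Qb$, which is non-zero. The genus of $D$ is $g=(d-1)(d-2)/2$, and
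\[
g-(2d-1)=\frac{d^2-7d+4}{2}>0\qquad(d\geqslant7).
\]
By Lemma \ref{orbits}, the orbit of $\alpha$ meets every subspace of $V$ of codimension at most $2d-1$. Theorem \ref{criterion} therefore applies.

Enlarge the field $k_1$ of that theorem so that $\pi$ is defined over it. The class of $\pi$ and the class $\alpha_{k_1}$ have the same image in $\Br\Qb(\PP^2)$, which is the direct limit of the groups $\Br k(\PP^2)$. After a further finite extension of $k_1$, they are equal in $\Br k_1(\PP^2)$. Now let $k/k_0$ be a finite Galois extension containing $k_1$. Theorem \ref{criterion} gives $Z(\alpha_k,B)\gg B/\log B$, and Lemma \ref{transfer} gives both conclusions.\qed

\paragraph{Proof of Theorem \ref{THB}.} Fix a birational map $\phi:\PP^2\dashrightarrow S$ over $k_0$. It is a morphism on the complement $\PP^2_\circ$ of a finite set. Let $\ell$ be the degree of $\phi^*L$ in $\mathrm{Pic}\,\PP^2_\circ=\Z$. The smooth members of $|eL|$ have genus
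\[
g=1+\tfrac12\left(e^2L^2+eL\cdot K_S\right).
\]
We take $e\geqslant4$ so large that $g\geqslant2e\ell$.

Choose dense open subsets of $\PP^2$ and of $S$ which are identified by $\phi$. We discard the members of $|eL|$ which do not meet this open subset of $S$, and those which contain the image of a curve contracted by $\phi$. These lie in a proper closed subset of $|eL|$. We also discard the thin set of Proposition \ref{generic}. Let $D$ be a remaining member.

The divisor $\phi^*D$ on $\PP^2_\circ$ has no contracted component, so its support is the strict transform of $D$. The closure $D'\subset\PP^2$ of this support is therefore a geometrically integral curve over $k_0$, of degree $d'\leqslant e\ell$. Put $U=\PP^2\smallsetminus D'$. By purity, removing finitely many points from $\overline U$ does not change its Brauer group. Pulling back by $\phi$ thus gives a $G_{k_0}$-equivariant map
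\[
V(D)\simeq\Br(\overline S\smallsetminus\overline D)[2]\longrightarrow\Br(\overline U)[2],
\]
which is injective because $\phi$ is birational. Let $V$ be its image.

Let $\pi:X\to\overline S$ be a conic bundle with discriminant $\overline D$, and let $\alpha\in V$ correspond to its class. Since $2d'-1<g$, Lemma \ref{orbits} shows that Theorem \ref{criterion} applies to $D'$, $V$ and $\alpha$. As in the previous proof, we choose $k$ so large that $\pi$ is defined over $k$, with class $\alpha_k$ in $\Br k(S)=\Br k(\PP^2)$. The set $Z(\alpha_k)$ is not thin. Nor is its intersection with the open set on which $\phi$ is an isomorphism. Lemma \ref{transfer}$(ii)$ concludes the proof.\qed

\paragraph{Proof of Theorem \ref{THC}.} Let $k_0$ be a field of definition of $D$, let $U=\PP^2_{k_0}\smallsetminus D$, and let $V=\Br(\overline U)[2]\simeq V(D)$. Lemma \ref{descent} identifies $V$ with a subgroup $A\subseteq\Br(U_{k_1})[2]$ whose elements all vanish at $x_0$. By Theorem \ref{kernel} and \eqref{thin}, the points $x\in U(k_1)$ with $\codim_AA_x\leqslant2d-1$ do not form a thin set. As $A$ has finitely many subspaces, there is a subspace $W$ of codimension at most $2d-1$ such that
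\[
E:=\{x\in U(k_1):A_x=W\}
\]
is not thin.

Let $\pi$ be a conic bundle with discriminant $D$ and residue $\alpha\in W$. Over some finite Galois extension $k/k_0$ containing $k_1$, it is defined and has class $\alpha_k$. The set $Z(\alpha_k)$ contains $E$, and $E$ is still not thin over $k$ by \cite[prop.~3.2.1]{SerreTG}. We conclude by Lemma \ref{transfer}$(ii)$.\qed

\paragraph{Proof of Theorem \ref{THD}.} Put $F(X_0,X_1)=X_1^df(X_0/X_1)$, and let $U\subset\PP^1_\Q$ be the complement of $F=0$. Since $d$ is even, the quaternion algebra $\beta_a=(a,f(t))$ is unramified at infinity. Hence $a\mapsto\beta_a$ defines a homomorphism $\Q^\times/\Q^{\times2}\to\Br(U)[2]$, and $\beta_a$ is the class of $\pi_a$. If $a\in\mathcal G$, then $Z(\beta_a)$ is not thin, by Lemma \ref{transfer}$(i)$ and \eqref{thin}. So $X_a$ has the Hilbert property by Lemma \ref{transfer}$(ii)$. Note that $1\in\mathcal G$.

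Let $T$ be the set of places $v$ such that $f$ takes no non-zero square value on $\Q_v$. It is finite, by the Weil bound for the curve $y^2=f(t)$ and Hensel's lemma. For $v\notin T$, all the classes $\beta_a$ vanish at a common point of $U(\Q_v)$. Put $r=2d+\#T$. We claim that
\begin{equation}\label{blocking}
\text{every subgroup of $\Q_{>0}^\times/\Q^{\times2}$ of dimension $r$ contains an element $a\neq1$ of $\mathcal G$.}
\end{equation}
Indeed, apply Theorem \ref{kernel} to the image of this subgroup in $\Br U$. For $\gg B/\log B$ points $x$ of height at most $B$, the elements $a$ of the subgroup with $\beta_a(x)=0$ form a subspace of codimension at most $r-1$, which contains some $a\neq1$. There are only $2^r-1$ possibilities for $a$. One of them therefore satisfies $Z(\beta_a,B)\gg B/\log B$ along a sequence of $B$ tending to infinity. By Lemma \ref{transfer}$(i)$, it belongs to $\mathcal G$.

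We apply \eqref{blocking} to a random subgroup. Fix $s>1$. Let $(\bm e_p)_p$ be independent random vectors in $\F_2^r$, such that $\bm e_p$ takes each non-zero value with probability $2^{1-r}/(p^s+1)$. This is possible since $2/(p^s+1)<1$. Almost surely, $\bm e_p=0$ for all but finitely many $p$. For a linear form $\lambda$ on $\F_2^r$, let $a_\lambda$ be the product of the primes $p$ with $\lambda(\bm e_p)=1$.

If $\lambda\neq0$, the events $\lambda(\bm e_p)=1$ are independent and have probability $1/(p^s+1)$. For every square-free $a\geqslant1$, we thus have
\[
\mathrm{Prob}(a_\lambda=a)=\frac{\zeta(2s)}{\zeta(s)}\,a^{-s}.
\]
The map $\lambda\mapsto a_\lambda$ is a homomorphism to $\Q_{>0}^\times/\Q^{\times2}$. If it is not injective, then $a_\lambda=1\in\mathcal G$ for some $\lambda\neq0$. If it is injective, then $a_\lambda\in\mathcal G$ for some $\lambda\neq0$, by \eqref{blocking}. Summing over the $2^r-1$ non-zero linear forms, we obtain
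\[
(2^r-1)\,\frac{\zeta(2s)}{\zeta(s)}\sum_{a\in\mathcal G}a^{-s}\geqslant1.
\]
Letting $s$ tend to $1$ gives
\[
\liminf_{s\to1^+}\,(s-1)\sum_{a\in\mathcal G}a^{-s}\geqslant\frac{1}{(2^r-1)\zeta(2)}>0,
\]
as required.\qed

\begin{thebibliography}{99}
\small
\bibitem{AW} N. Achenjang and K. Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.
\bibitem{AM} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) 25 (1972), 75--95.
\bibitem{BFP} L. Bary-Soroker, A. Fehm and S. Petersen, \emph{On varieties of Hilbert type}, Ann. Inst. Fourier 64 (2014), 1893--1901.
\bibitem{Beauville} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194, Springer, 1986, 8--18.
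\bibitem{BMS} T. D. Browning, L. Matthiesen and A. N. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. 180 (2014), 381--402.
\bibitem{Campana} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004), 499--630.
\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.
\bibitem{CZ} P. Corvaja and U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017), 579--602.
\bibitem{DaSilva} M. Da Silva, \emph{Solubility of a family of conics with polynomial coefficients in many variables}, arXiv preprint, 2025.
\bibitem{Demeio} J. L. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.
\bibitem{DLS} K. Destagnol, J. Lyczak and E. Sofos, \emph{Local solubility in generalised Ch\^atelet varieties}, arXiv:2504.11388.
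\bibitem{DJR} J. Diller, L. Ji and E. Riedl, \emph{Nonexistence of degree two rational multisections of conic bundles over the plane}, arXiv:2609.00185.
\bibitem{FS} C. Frei and E. Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.
\bibitem{GGSW} A. Gamburd, A. Ghosh, P. Sarnak and J. P. Whang, \emph{On indefinite integral ternary quadratic forms}, preprint, 2026.
\bibitem{Guo} C. R. Guo, \emph{On solvability of ternary quadratic forms}, Proc. London Math. Soc. (3) 70 (1995), 241--263.
\bibitem{GM} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. 78 (1984), 127--130.
\bibitem{HB} D. R. Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford 37 (1986), 27--38.
\bibitem{Iwaniec} H. Iwaniec, \emph{Rosser's sieve}, Acta Arith. 36 (1980), 171--202.
\bibitem{Janssen} W. A. M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. 266 (1983), 115--133.
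\bibitem{KM} J. Koll\'ar and M. Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. 139 (2017), 915--936.
\bibitem{Lamotke} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology 20 (1981), 15--51.
\bibitem{LM} D. Loughran and L. Matthiesen, \emph{Frobenian multiplicative functions and rational points in fibrations}, arXiv:1904.12845.
\bibitem{LRS} D. Loughran, N. Rome and E. Sofos, \emph{The leading constant for rational points in families}, arXiv:2210.13559.
\bibitem{LS} D. Loughran and A. Smeets, \emph{Fibrations with few rational points}, Geom. Funct. Anal. 26 (2016), 1449--1482.
\bibitem{MM} A. Massarenti and M. Mella, \emph{On the birational geometry of conic bundles over the projective space}, Math. Nachr. 297 (2024).
\bibitem{Mella} M. Mella, \emph{On the unirationality of 3-fold conic bundles}, arXiv:1403.7055.
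\bibitem{Sarkisov} V. G. Sarkisov, \emph{On conic bundle structures}, Math. USSR-Izv. 20 (1983), 355--390.
\bibitem{Serre90} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\Br_2(\Q(T_1,\ldots,T_n))$}, C. R. Acad. Sci. Paris S\'er. I 311 (1990), 397--402.
\bibitem{SerreMW} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.
\bibitem{SerreTG} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.
\bibitem{Sofos16} E. Sofos, \emph{Serre's problem on the density of isotropic fibres in conic bundles}, Proc. London Math. Soc. (3) 113 (2016), 261--288.
\bibitem{Sofos26} E. Sofos, \emph{Serre's problem on statistics of Brauer symbols}, arXiv:2609.13142.
\end{thebibliography}

\end{document}
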